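# Hydrodynamics for ASEP with arbitrary local boundary dynamics and defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbour asymmetric simple exclusion process on a segment. At each end, a reservoir modifies a window of $K$ sites with arbitrary rates, and finitely many conservative defects of the same kind may be placed in the bulk. These mechanisms run at the speed of the bulk. They need not be attractive, reversible or close to a solvable case. We show that each of them enters the macroscopic description through a single number, its capacity. The hydrodynamic limit is the Burgers equation with the flux limited by these capacities. We also obtain a strong law of large numbers for the current and the hydrostatic limit. Without defects, the latter is the usual phase diagram of the open ASEP. No correlation estimate is used.

## 1. Introduction

How much of a microscopic reservoir survives at the macroscopic scale? For the symmetric exclusion process, Erignoux, Gonçalves and Nahum [EGN] considered slowed, non-reversible reservoirs acting on a finite window. They found a nonlinear boundary condition that involves all the rates. For driven systems a more rigid answer is expected. The theory of boundary-induced phase transitions [Kr, PS] assigns an effective density to each reservoir and selects the stationary state by an extremal current principle. Likewise, a localized obstacle should act only by bounding the current [JL].

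For the asymmetric simple exclusion process (ASEP), this picture has been established for special mechanisms. Liggett [L1] treated reservoirs that mimic a Bernoulli configuration, and the matrix ansatz [DEHP] gives the stationary state for reservoirs acting on one site. Bahadoran [B2] proved the hydrodynamic and hydrostatic limits for attractive systems with reservoirs of Liggett's type. Xu [Xu] treated one-site reservoirs that are weakened or work against the drift. For obstacles, Seppäläinen [Se] derived the hydrodynamic limit of the totally asymmetric process with a slow bond. Bahadoran [B1] treated local perturbations under a macroscopic stability assumption, a coupling property typical of attractive systems.

General finite-range reservoirs were considered by Großkinsky [Gr] and Sonigo [So]. The latter proved a strong law for the current of the totally asymmetric process on the half-line, for certain mechanisms whose input stays below the maximal current. To our knowledge, neither this law nor the hydrodynamic or hydrostatic limit was known for a general mechanism.

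The obstruction is that a mechanism which reads several sites need not preserve order, so a discrepancy entering its window can multiply. Even the answer is not obvious. Consider a reservoir that injects quickly when its window is crowded and slowly when it is sparse. It might sustain two different currents, and its macroscopic effect would then depend on its history.

We prove that this never happens, assuming only that particles can jump forward inside the windows. Each mechanism has a capacity, which is the current it produces when nothing obstructs it. With two reservoirs of capacities $\mathsf J_0,\mathsf J_1$ and no defect, the density solves
$$
\partial_t\rho+\partial_x f(\rho)=0,\qquad f(\rho)=(1-q)\rho(1-\rho),
\tag{1.1}
$$
where $q$ is the rate of backward jumps. The boundary conditions are those of Bardos, le Roux and Nédélec [BLN], with data $\rho_-\le\frac12\le\rho_+$ given by $f(\rho_-)=\mathsf J_0$ and $f(\rho_+)=\mathsf J_1$. Each defect adds a constraint on the flux, and the stationary current is the smallest of all the capacities.

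In [EGN], the slowness of the reservoirs allows a comparison with a tractable reference measure. This yields replacement lemmas for time integrals of the boundary terms, valid for any initial law. The hydrostatic limit is then read from the long-time behaviour of the limiting equation, as in [LT]. We follow this last step in Section 5.

Our mechanisms carry no small parameter. However, a mechanism that works below the maximal current falls behind a saturated reservoir by a mass that grows linearly in time. This mass consists of low-priority particles, which screen the window from the rest of the configuration (Lemma A.2). As a result, a regime with a smaller current can be nucleated inside one with a larger current, and may then last forever (Proposition A.4). These two statements are the new part of the argument. The control of priorities by a blocking measure is borrowed from [FKS, BS]. The escape of discrepancies from a subcritical boundary is already used in [So], and variational formulas like ours appear in [Se, IM].

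Some questions remain open. We give no formula for the capacity; deciding whether it is maximal contains the slow bond problem [BSS]. We do not locate the stationary shock when two mechanisms share the smallest capacity. We also do not prove convergence in law of the half-line process.

Section 2 contains the model and the results. The hydrodynamic limit is proved in Section 3, the law of large numbers for the current in Section 4, and the hydrostatic limit in Section 5. Appendix A, which is independent of these sections, contains the replacement lemma. Appendix B proves uniqueness for the limiting equation.

## 2. Model and results

### 2.1. The microscopic model

Fix $q\in[0,1)$ and $K\ge1$. Set $v=1-q$, $f(\rho)=v\rho(1-\rho)$ and $\bar J=f(\frac12)=v/4$.

A *mechanism* is a family of rates $c(\omega,\omega')\ge0$, indexed by pairs of distinct elements of $\{0,1\}^K$. It is *conservative* if it preserves the number of particles. Write $\omega^{x,x+1}$ for $\omega$ with the values at $x$ and $x+1$ exchanged. All mechanisms are assumed to satisfy
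$$
c(\omega,\omega^{x,x+1})>0\quad\text{whenever } 1\le x<K,\ \omega(x)=1,\ \omega(x+1)=0. \tag{H0}
$$
This is automatic when arbitrary rates are superposed on the exclusion jumps.

Fix points $0=a_0<a_1<\dots<a_m=1$. Let $\mathcal A$ be the set of these points and $d$ the smallest gap between them. In $\Lambda_N=\{1,\dots,N\}$, consider the windows
$$
W_i=\lfloor a_iN\rfloor+\{1,\dots,K\}\quad(0\le i<m),\qquad W_m=\{N-K+1,\dots,N\}.
$$
The window $W_i$ carries a mechanism $c_i$, which is conservative for $0<i<m$. A bond is *ordinary* if it is not contained in a window. The process $\eta_t$ on $\{0,1\}^{\Lambda_N}$ has generator
$$
\begin{aligned}
\mathcal L_NF(\eta)={}&\sum_{(x,x+1)\text{ ordinary}}\big[\eta(x)(1-\eta(x+1))+q\,\eta(x+1)(1-\eta(x))\big]\big[F(\eta^{x,x+1})-F(\eta)\big]\\
&+\sum_{i=0}^m\sum_{\omega}c_i(\eta|_{W_i},\omega)\big[F(\eta^{i,\omega})-F(\eta)\big],
\end{aligned}
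$$
where $\eta^{i,\omega}$ equals $\omega$ on $W_i$ and $\eta$ elsewhere.

We use the graphical construction. Each ordinary bond has a *right clock* of rate $1$, which turns $10$ into $01$, and a *left clock* of rate $q$, which turns $01$ into $10$. Each window has one clock of rate $c_i(\omega,\omega')$ for each transition $\omega\to\omega'$.

We also need infinite systems with a single window $\{1,\dots,K\}$ and all other bonds ordinary:

- a *source* lives on $\{1,2,\dots\}$;
- a *sink* lives on $\{\dots,K-1,K\}$;
- a *defect* lives on $\mathbb Z$ and has a conservative mechanism.

The map $\eta\mapsto1-\eta(K+1-\cdot)$ preserves the bulk dynamics, the current and (H0), and it turns a sink into a source. It therefore suffices to discuss sources and defects.

For these, let $J_t$ be the net number of particles that cross $(K,K+1)$ up to time $t$. Its instantaneous rate is
$$
w(\eta)=\eta(K)(1-\eta(K+1))-q\,\eta(K+1)(1-\eta(K)).
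$$
The *capacity* is
$$
\mathsf J=\max\{\mu(w):\mu\text{ is stationary for the infinite system}\}.
$$
The maximum exists by compactness, and $0\le\mathsf J\le\bar J$ by (A.2) below. We denote by $\mathsf J_i$ the capacity of $c_i$, viewed as a source if $i=0$, a sink if $i=m$, and a defect otherwise.

### 2.2. Hydrodynamic equation and uniqueness

We describe the limit by a height function $u$, with density $\rho=\frac12-\partial_xu$ and flux $\partial_tu$.

**Definition 2.1.** Let $u_0$ be $\frac12$-Lipschitz on $[0,1]$. A *solution* with initial value $u_0$ is a Lipschitz function $u$ on $[0,\infty)\times[0,1]$ that is $\frac12$-Lipschitz in space, satisfies $u(0,\cdot)=u_0$, and has the following properties for all rational $s\ge0$ and $\delta,r>0$.

**(S1)** If $3\delta<\operatorname{dist}(x,\mathcal A)$, then
$$
u(s+\delta,x)=\min_{y\in[0,1]}\Big\{u(s,y)+\bar J\delta+\frac{(x-y)^2}{4v\delta}\Big\}.
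$$

**(S2)** For every $i$, $\;u(s+\delta,a_i)-u(s,a_i)\le\mathsf J_i\delta$.

**(S3)** If $3\delta<r<d$ and $u(s,x)\ge u(s,a_i)$ for all $x\in[0,1]$ with $|x-a_i|\le r$, then equality holds in (S2).

By continuity, (S1) and (S2) extend to real $s$ and $\delta$. Condition (S1) is the Hopf–Lax formula for (1.1). Its minimizers satisfy $|x-y|\le v\delta$, because $u(s,\cdot)$ is $\frac12$-Lipschitz.

Let $A(x)=\bar J$ for $x\notin\mathcal A$ and $A(a_i)=\mathsf J_i$. For absolutely continuous paths $\gamma$ in $[0,1]$, define
$$
\mathcal I_{s,t}(\gamma)=\int_s^t\Big(\frac{\dot\gamma(r)^2}{4v}+A(\gamma(r))\Big)dr,\qquad
U[u_0](t,x)=\inf_{\gamma(t)=x}\big\{u_0(\gamma(0))+\mathcal I_{0,t}(\gamma)\big\}.
\tag{2.1}
$$

**Lemma 2.2 (Uniqueness).** *Every solution with initial value $u_0$ equals $U[u_0]$.*

The proof is in Appendix B. Existence is a by-product of Section 3.

### 2.3. Hydrodynamic limit

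Let $Q_t$ be the net number of particles created by $c_0$ up to time $t$, and set
$$
h_t(x)=Q_t+\sum_{y=1}^x\big(\tfrac12-\eta_t(y)\big),\qquad u^N(t,x/N)=N^{-1}h_{tN}(x).
$$
We interpolate $u^N$ linearly in space. By conservation of mass, $h_t(x)-h_0(x)$ is the current through $(x,x+1)$ whenever this bond is ordinary.

**Theorem 2.3.** *For all $T,\varepsilon>0$,*
$$
\lim_{N\to\infty}\ \sup_{\eta}\ \mathbb P_\eta\Big(\sup_{t\le T,\ x\in[0,1]}\big|u^N(t,x)-U[u^N(0,\cdot)](t,x)\big|>\varepsilon\Big)=0 .
$$
*In particular, suppose that the empirical measure $N^{-1}\sum_x\eta_0(x)\delta_{x/N}$ converges weakly in probability to $\rho_0(x)dx$. Put $u_0(x)=\int_0^x(\frac12-\rho_0)$. Then the empirical measure at time $tN$ converges weakly in probability to $\big(\frac12-\partial_xU[u_0](t,x)\big)dx$.*

**Remark 2.4.** For $m=1$, the limit is the solution of (1.1) described in the introduction. Indeed, take the one-site source that injects at rate $\lambda\le\frac12$ and removes at rate $q(1-\lambda)$. It leaves the Bernoulli measure of density $\lambda$ invariant, so its capacity is $f(\lambda)$ by Theorem 2.5(iii) below. For such reservoirs the limit is the entropy solution in the sense of [BLN], by [B2]. But (2.1) depends on the reservoirs only through their capacities.

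### 2.4. The current

The *vacuum* of a source is the empty configuration. The vacuum of a defect is $\mathbf 1_{\{x\le0\}}$. A configuration is *finite* if it differs from the vacuum at finitely many sites.

**Theorem 2.5.** *Consider a source or a defect.*

*(i) From every initial configuration, $\limsup_t J_t/t\le\mathsf J$ almost surely.*

*(ii) From every finite configuration, $J_t/t\to\mathsf J$ almost surely.*

*(iii) For a source, if $n^{-1}\sum_{x\le n}\eta_0(x)\to\rho$, then $J_t/t\to\min\{\mathsf J,f(\rho\vee\frac12)\}$ in probability.*

### 2.5. Hydrostatic limit

Set $\mathsf J_{\min}=\min_i\mathsf J_i$ and $I=\{i:\mathsf J_i=\mathsf J_{\min}\}$. Define $\kappa\in[0,\frac12]$ by $f(\frac12\pm\kappa)=\mathsf J_{\min}$, that is, $v\kappa^2=\bar J-\mathsf J_{\min}$. Let
$$
\mathcal E=\Big\{x\mapsto\min_{i\in I}\big(B_i+\kappa|x-a_i|\big)\ :\ B\in\mathbb R^I\Big\}.
$$

**Theorem 2.6.** *Let $\mu_N^{ss}$ be any stationary measure of $\mathcal L_N$. Its mean current converges to $\mathsf J_{\min}$. Under $\mu_N^{ss}$, the uniform distance from $u^N(0,\cdot)$ to $\mathcal E$ tends to zero in probability.*

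Thus, if $\mathsf J_{\min}=\bar J$, the stationary density is $\frac12$. If $I=\{i\}$, it is $\frac12+\kappa$ to the left of $a_i$ and $\frac12-\kappa$ to its right. For $m=1$ these are the maximal current, low density and high density phases.

**Remark 2.7.** Some assumption like (H0) is needed. Without it, the first site of a window could be frozen and serve as a switch between two different reservoirs.

## 3. Proof of Theorem 2.3

### 3.1. Heuristic argument

Away from $\mathcal A$ and for short macroscopic times, the system is an ordinary ASEP, which gives (S1). At $a_i$, the increment of the height is the time integral of $w$ plus a negligible martingale. We must replace $w$ in this integral by a constant.

Lemma A.1 says that the time average of $w$ is asymptotically at most $\mathsf J_i$. It equals $\mathsf J_i$ if the density is at most $\frac12$ downstream and at least $\frac12$ upstream. These two statements are (S2) and (S3). They hold for arbitrary sequences of initial configurations, so they can be applied at any time through the Markov property.

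### 3.2. Tightness

The functions $u^N(0,\cdot)$ vanish at $0$ and are $\frac12$-Lipschitz, and $u_0\mapsto U[u_0]$ is a contraction for the uniform norm. By passing to subsequences, it suffices to treat deterministic initial configurations for which $u^N(0,\cdot)$ converges uniformly to some $u_0$.

At an ordinary bond, the height changes by at most one at each ring, and rings occur at rate at most $2$. Apply the law of large numbers for Poisson processes at finitely many positions. For all $T,\varepsilon>0$, with probability tending to one,
$$
|u^N(t,x)-u^N(s,y)|\le2|t-s|+\tfrac12|x-y|+\varepsilon\qquad(s,t\le T,\ x,y\in[0,1]).
$$
Hence the laws of $u^N$ are tight. Their limit points are carried by Lipschitz functions that are $\frac12$-Lipschitz in space and start from $u_0$.

### 3.3. Characterization of the limit points

We use two standard facts.

**(F) Finite propagation.** Suppose two systems have the same rules, clocks and initial configuration within distance $rN$ of an ordinary bond. If $3\delta<r$, their currents through this bond agree up to time $\delta N$ with probability tending to one, uniformly in the configurations. Indeed, a discrepancy must cross $rN-O(1)$ ordinary bonds in succession, and each of them rings at rate at most $2$.

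**(R) Hydrodynamics on $\mathbb Z$.** Consider the ASEP on $\mathbb Z$ with deterministic initial configurations whose rescaled heights converge locally uniformly to $g$. Then the rescaled height at $(\delta,x)$ converges in probability to
$$
\min_{y\in\mathbb R}\Big\{g(y)+\bar J\delta+\frac{(x-y)^2}{4v\delta}\Big\}.
$$
This is Rezakhanlou's theorem [Re], written for heights. It passes from product initial laws to deterministic ones by (F) and the fact that common clocks preserve the order of height functions.

**Proposition 3.1.** *Every limit point $\mathbb Q$ of the laws of $u^N$ is carried by solutions.*

*Proof.* Fix $\varepsilon>0$. If $3\delta<\operatorname{dist}(x,\mathcal A)$, then
$$
\sup_\eta\mathbb P_\eta\Big(\Big|u^N(\delta,x)-\min_y\Big\{u^N(0,y)+\bar J\delta+\frac{(x-y)^2}{4v\delta}\Big\}\Big|>\varepsilon\Big)\to0 .
$$
Otherwise, a sequence of offending configurations would have a subsequence with converging initial heights, contradicting (F) and (R).

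Similarly, for $3\delta<d$, (F) and Lemma A.1(i) give
$$
\sup_\eta\mathbb P_\eta\big(u^N(\delta,a_i)-u^N(0,a_i)>\mathsf J_i\delta+\varepsilon\big)\to0 .
$$
Apply these bounds at time $sN$ by the Markov property. The exceptional sets are open, so the Portmanteau theorem shows that they are $\mathbb Q$-null. Taking countably many parameters, and using continuity and additivity in time, we obtain (S1) and (S2).

For (S3), fix $3\delta<r<d$. We claim that there is $\varepsilon'>0$ such that, for all large $N$,
$$
\mathbb P_\eta\big(|u^N(\delta,a_i)-u^N(0,a_i)-\mathsf J_i\delta|>\varepsilon\big)\le\varepsilon
\tag{3.1}
$$
whenever $\min_{|x-a_i|\le r}u^N(0,x)>u^N(0,a_i)-\varepsilon'$.

If not, (3.1) fails along a subsequence of configurations for which $\varepsilon'$ can be taken to zero. Replace these configurations by the vacuum beyond distance $rN$ from $a_iN$. They then satisfy the hypothesis of Lemma A.1(ii). That lemma and (F) give a contradiction.

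By the Markov property and Portmanteau, the open set
$$
\Big\{\min_{|x-a_i|\le r}u(s,x)>u(s,a_i)-\varepsilon',\ \ |u(s+\delta,a_i)-u(s,a_i)-\mathsf J_i\delta|>\varepsilon\Big\}
$$
has $\mathbb Q$-probability at most $\varepsilon$. Letting $\varepsilon\to0$ proves (S3) almost surely, for each of the countably many parameters. ∎

By Lemma 2.2, $\mathbb Q$ is the point mass at $U[u_0]$. This proves the first assertion of Theorem 2.3. For the second, the hypothesis gives $u^N(0,\cdot)\to u_0$ uniformly in probability, and uniform convergence of the heights implies weak convergence of their spatial derivatives. ∎

## 4. Law of large numbers for the current

We prove Theorem 2.5. Apply Lemma A.1 with $t=1$ and a constant sequence of initial configurations. This gives (i) and (ii) along integer times. The number of rings of the bond $(K,K+1)$ during $[n,n+1]$ is almost surely $o(n)$, so both hold along real times.

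For (iii), put the source in a system of size $N$, with $m=1$ and any sink, and fix $0<t<\frac13$. By (F) and Theorem 2.3, $J_{tN}/N$ converges in probability to $U[u_0](t,0)$, where $u_0(y)=(\frac12-\rho)y$.

Appendix B shows that the infimum in (2.1) is attained by a $v$-Lipschitz path. Such a path ends at $0$ and so cannot visit $1$. If it starts at $y$ and first reaches $0$ at time $s$, its cost is at least
$$
u_0(y)+\bar Js+\frac{y^2}{4vs}+\mathsf J(t-s).
$$
Equality holds for the path that moves at constant speed and then stays at $0$. Minimizing over $y\ge0$ gives $sf(\rho\vee\frac12)+\mathsf J(t-s)$. Minimizing over $s\in[0,t]$ proves (iii). ∎

## 5. Hydrostatic limit

We first study the equation for long times.

**Lemma 5.1.** *Uniformly over $\frac12$-Lipschitz $u_0$ with $u_0(0)=0$, the function $U=U[u_0]$ satisfies $|U(t,x)-\mathsf J_{\min}t|\le C$ for $t\ge1$, and $\operatorname{dist}(U(t,\cdot),\mathcal E)\to0$ as $t\to\infty$.*

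*Proof.* Since $A\ge\mathsf J_{\min}$, we have $U(t,x)\ge\mathsf J_{\min}t-\frac12$. For the upper bound, wait at some $a_i$ with $i\in I$ until time $t-1$, and then move to $x$ at constant speed.

If $\kappa=0$, then $A\equiv\bar J$ and
$$
0\le U(t,x)-\bar Jt-\min u_0\le\frac1{4vt},
$$
which proves the second claim.

Suppose $\kappa>0$. Outside $\{a_i:i\in I\}$, the function $A-\mathsf J_{\min}$ is bounded below by a positive constant. Hence there is $t_0$, independent of $u_0$ and $x$, with the following property. For $t\ge t_0$, every path whose cost is within $1$ of $U(t,x)$ visits $\{a_i:i\in I\}$ during $[0,t/2]$.

Any path has $\dot\gamma=0$ almost everywhere on $\{\gamma\in\mathcal A\}$. Off $\mathcal A$ we have $A=\mathsf J_{\min}+v\kappa^2$. Therefore, almost everywhere,
$$
\frac{\dot\gamma^2}{4v}+A(\gamma)\ge\mathsf J_{\min}+\kappa|\dot\gamma| .
$$
Equality holds while the path waits at some $a_i$ with $i\in I$, or moves at speed $2v\kappa$. For $t\ge\max\{t_0,1/(v\kappa)\}$, a path at this speed reaches any point within time $t/2$. Consequently
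$$
U(t,x)=\mathsf J_{\min}t+\min_{i\in I}\Big\{\inf_{s\le t/2}\big(U(s,a_i)-\mathsf J_{\min}s\big)+\kappa|x-a_i|\Big\},
$$
and this function of $x$ belongs to $\mathcal E$. ∎

*Proof of Theorem 2.6.* Start the process from $\mu_N^{ss}$. Then $u^N(t,\cdot)-u^N(t,0)$ has the same law as $u^N(0,\cdot)$, and $\mathcal E$ is invariant under addition of constants. Apply Theorem 2.3, let $N\to\infty$, and then let $t\to\infty$ in Lemma 5.1. This proves the statement on the profile.

Let $j_N$ be the stationary mean current. The variable $u^N(t,K/N)-u^N(0,K/N)$ has mean $tj_N$ and is bounded in $L^2$ for fixed $t$. Theorem 2.3 and Lemma 5.1 give $\limsup_N|j_N-\mathsf J_{\min}|\le C/t$ for every $t\ge1$. ∎

## Appendix A. The replacement lemma

Throughout this appendix, a source or a defect is fixed. All processes are built from the same clocks.

### A.1. Arms and the saturated reservoir

For $y\ge0$, put $\sigma^+(y)=\eta(K+y)$. For a defect, also put $\sigma^-(y)=1-\eta(1-y)$. We call $(\sigma^\pm(y))_{y\ge1}$ the *arms* of $\eta$. For a source, the sign $\pm$ takes only the value $+$.

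In these coordinates, each arm is an ASEP with drift away from the window. The vacuum has an empty window and empty arms. When we discuss an arm, the words particle, hole, right and left refer to these coordinates.

The bond $(0,1)$ of an arm is its *contact*, and $J_t^\pm$ is the current through it. Thus $J^+=J$ and, by conservation, $|J^-_t-J_t|\le K$.

**Lemma A.1 (Replacement lemma).** *Let $t>0$, let $\eta^n$ be any sequence of initial configurations, and let $J^n$ be the corresponding currents.*

*(i) Almost surely, $\limsup_n J^n_{tn}/(tn)\le\mathsf J$.*

*(ii) Suppose that each arm $\sigma^n$ of $\eta^n$ is empty beyond distance $Cn$, for a fixed $C$, and that*
$$
\sup_{y\ge0}\sum_{z=1}^y\big(\sigma^n(z)-\tfrac12\big)=o(n).
$$
*Then $J^n_{tn}/(tn)\to\mathsf J$ almost surely.*

A *driven arm* is a process $\sigma_t$ on $\{1,2,\dots\}$ that follows the clocks of the bonds $(y,y+1)$, $y\ge1$, and has an input $b_t\in\{0,1\}$. A right ring of the contact replaces $\sigma(1)$ by $\max\{\sigma(1),b_{t-}\}$. A left ring replaces it by $\min\{\sigma(1),b_{t-}\}$.

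The arms of $\eta$ are driven arms with $b=\sigma(0)$. The *saturated arm* $\hat\sigma$ is the driven arm with $b\equiv1$, and we write $\hat J$ for its current. The updates are monotone, so ordered inputs and ordered initial configurations give ordered driven arms.

For any driven arm $\sigma$ with current $J$, and any saturated arm $\hat\sigma$,
$$
\hat J_t\ \ge\ J_t-\sup_{y\ge0}\sum_{z=1}^y\big(\hat\sigma_0(z)-\sigma_0(z)\big).
\tag{A.1}
$$
To prove this, let $H_t(y)=J_t-\sum_{z=1}^y\sigma_t(z)$, and define $\hat H$ likewise. For $y\ge1$, right and left rings of $(y,y+1)$ replace $H(y)$ by
$$
\min\{H(y-1),H(y+1)+1\}\quad\text{and}\quad\max\{H(y-1)-1,H(y+1)\},
$$
respectively. After a right ring of the contact, $H(0)\le H(1)+1$ and $\hat H(0)=\hat H(1)+1$. A left ring of the contact does not increase $H(0)$ and leaves $\hat H(0)$ unchanged. Every inequality $H\le\hat H+\text{const}$ is therefore preserved, which gives (A.1).

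We recall two facts about the ASEP on $\mathbb Z$, from [L2] and [L3, Chapter VIII]. Its translation-invariant stationary measures are the mixtures of Bernoulli measures. Each Bernoulli measure is extremal among the stationary measures.

In a stationary state of a source, a defect or a saturated arm, all bonds of an arm carry the same mean current. Any limit of spatial averages of the shifted state is translation invariant and stationary for the ASEP on $\mathbb Z$. Hence
$$
\text{every stationary mean current belongs to }[0,\bar J].
\tag{A.2}
$$

### A.2. Screening

Given $\eta_0$ and $R\ge1$, let $\zeta_0$ be the *truncation* of $\eta_0$, obtained by emptying each arm beyond site $R$. Let $\eta_t$ and $\zeta_t$ be the corresponding processes. Let $\hat J^\pm$ be the currents of the saturated arms started from the arms of $\eta_0$. For fixed $j\ge0$ and $\varepsilon>0$, define
$$
E_T=\{\hat J^\pm_t\ge(j+2\varepsilon)t\ \text{ for each arm and all }t\ge T\},
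$$
$$
B_T(\eta)=\{J_t^\eta\le(j+\varepsilon)t\ \text{ for all }t\ge T\},
$$
and define $B_T(\zeta)$ in the same way.

**Lemma A.2.**
$$
\lim_{T\to\infty}\ \limsup_{R\to\infty}\ \sup_{\eta_0}\ \mathbb P\big(E_T\cap(B_T(\eta)\,\triangle\,B_T(\zeta))\big)=0 .
$$

*Proof.* Let $\tau$ be the first time at which a contact rings while $\eta$ and $\zeta$ differ at site $1$ of that arm. Before $\tau$, the two processes have the same window and the same contact currents. The event in the statement therefore implies $\tau<\infty$.

To have $\tau\le T$, a discrepancy must cross $R$ successive bonds before time $T$. Thus $\sup_{\eta_0}\mathbb P(\tau\le T)\to0$ as $R\to\infty$. It remains to treat $T<\tau<\infty$, which we do separately for each arm on which $\tau$ may occur.

*Marked particles.* Let $\underline\sigma$, $\sigma$ and $\hat\sigma$ be the arm of $\zeta$, the arm of $\eta$ and the saturated arm. We have $\underline\sigma\le\hat\sigma$ at all times, and $\underline\sigma\le\sigma\le\hat\sigma$ before $\tau$.

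Place a *marked particle* at each site where $\hat\sigma-\underline\sigma=1$. Marked particles make nearest-neighbour jumps. They are created or removed only at site $1$, as follows, where $b$ is the input of $\underline\sigma$:

- a right ring with $b=0$ and $\hat\sigma(1)=0$ creates one;
- a left ring with $b=0$ and $\underline\sigma(1)=1$ creates one;
- a right ring with $b=1$ removes the one at site $1$, if there is one.

The net number created is therefore $D_t=\hat J_t-\underline J_t$, where $\underline J$ is the contact current of $\underline\sigma$. Label the marked particles from left to right by $1-D_t,\,2-D_t,\dots$. Each keeps its label as long as it is present.

*Colours.* Define $\chi_t\in\{0,1\}^{\mathbb Z}$, starting from $\chi_0(i)=\mathbf 1_{\{i\ge1\}}$. Whenever the labels $i$ and $i+1$ occupy neighbouring sites, the clocks of the bond between them act on $(\chi(i),\chi(i+1))$ by the usual exclusion rule. There are no other updates.

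Before $\tau$, two properties hold:

- $\chi_t(i)$ is the value of $\sigma_t$ at the position of label $i$, for every label present;
- $\chi_t(i)=0$ for all $i\le-D_t$.

Both hold initially. A ring between two marked sites acts identically on $\sigma$ and $\chi$. A marked particle that jumps to an unmarked site carries its value of $\sigma$ with it. Finally, before $\tau$, every marked particle that is created or removed has $\sigma=0$. So both properties persist.

On the event in the statement, one of $B_T(\eta)$ and $B_T(\zeta)$ holds, and the two currents agree before $\tau$. If $\tau>T$ occurs on our arm, we conclude that
$$
D_{\tau-}\ge\varepsilon\tau-K,\qquad \chi_{\tau-}(1-D_{\tau-})=1.
\tag{A.3}
$$

*The law of the colours.* Rings between two marked sites affect neither $\zeta$ nor $\hat\sigma$. We may therefore drive $\chi$ by fresh independent clocks attached to the pairs of labels. This does not change the joint law of $\chi$, $\zeta$, $\hat\sigma$ and the contact clocks.

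Let $\mathcal G$ be generated by the entire trajectories of $\zeta$ and $\hat\sigma$ and by the contact clocks. Given $\mathcal G$, the process $\chi$ is an ASEP on $\mathbb Z$ whose bonds are switched on and off according to a deterministic schedule.

Suppose $q>0$. The product measure $\pi$ with $\pi(\chi(i)=1)=(1+q^i)^{-1}$ is reversible for each single bond, so it is preserved under any schedule. Moreover,
$$
\pi(\{\chi_0\})=\prod_{i\ge1}(1+q^i)^{-1}\prod_{i\ge0}(1+q^i)^{-1}>0 .
$$
It follows that, with $\theta=\max\{q,\frac12\}$,
$$
\mathbb P(\chi_{t-}(i)=1\mid\mathcal G)\le C_q\,\theta^{|i|}\qquad(t>0,\ i\le0).
$$
For $q=0$ this is trivial, since $\chi_t=\chi_0$.

Both $D$ and the ring times of the contact are $\mathcal G$-measurable. Sum the last bound over the rings after time $T$. For $T\ge(K+1)/\varepsilon$, the probability that (A.3) holds at one of these rings is at most
$$
2C_q\int_T^\infty\theta^{\,\varepsilon t-K-1}\,dt .
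$$
This bound does not depend on $R$ or $\eta_0$, and it tends to zero as $T\to\infty$. ∎

### A.3. Selection of the current

Let $\mathcal T_j$ be the set of configurations from which $J_t/t\to j$ almost surely.

**Lemma A.3.** *If $\eta\in\mathcal T_j$ and $\eta'$ is obtained from $\eta$ by finitely many transitions of positive rate, then $\eta'\in\mathcal T_j$.*

*Proof.* It suffices to treat one transition. Add to its clock an extra ring at an independent uniform time in $[0,\delta]$. The law of the modified Poisson process is absolutely continuous with respect to the original one. So the process started from $\eta$ with the modified clocks still satisfies $J_t/t\to j$ almost surely.

Suppose that no original clock involving the sites of this transition rings during $[0,\delta]$. Then, after time $\delta$, this process coincides with the one started from $\eta'$ with the original clocks. The probability of that event tends to one as $\delta\to0$. ∎

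**Proposition A.4.** *Let $0\le j<j'$. Suppose there is $\eta\in\mathcal T_j$ such that the saturated arms started from the arms of $\eta$ satisfy $\liminf_t\hat J_t^\pm/t\ge j'$ almost surely. Then $\mathcal T_{j'}$ is empty.*

*Proof.* Take $\varepsilon=(j'-j)/3$ in the definitions of $E_T$ and $B_T$. We use two elementary observations.

First, the current into a driven arm never exceeds its initial number of holes. An arm whose current diverges therefore has infinitely many holes.

Second, suppose the arm $\sigma^+$ has a hole and the window is not empty. Shift the particles that precede the first hole one step forward. By (H0), the rightmost particle of the window can then move into the arm by forward jumps. The net effect is to remove this particle from the window and fill the first hole of the arm.

*Step 1: a finite configuration with a small current.* We claim that there are a finite configuration $\omega$ with empty window and a time $T_0$ such that
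$$
\mathbb P_\omega(B_T)\ge\tfrac12\qquad\text{for all }T\ge T_0.
\tag{A.4}
$$
For a source with no transition out of the empty window, take the vacuum, from which $J\equiv0$.

In all other cases, empty the window of $\eta$ by the operation just described. By Lemma A.3 and (A.1), the resulting configuration still satisfies the hypotheses. For it, $\mathbb P(E_T\cap B_T(\eta))\to1$ as $T\to\infty$. By Lemma A.2, we can choose $T_0$ and then $R$ so that its truncation $\omega$ satisfies $\mathbb P_\omega(B_{T_0})\ge\frac12$. The events $B_T$ increase with $T$, which gives (A.4).

*Step 2: planting $\omega$.* Suppose that $\eta^*\in\mathcal T_{j'}$. Each arm of $\eta^*$ has infinitely many holes. Let $n$ be the largest number of particles in an arm of $\omega$.

From $\eta^*$ we can reach a configuration with an empty window in which the first $n$ sites of each arm are occupied. To do so, first empty the window. If $n=0$, nothing more is needed. Otherwise repeat the following operation $n$ times.

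- For a source, use a transition out of the empty window, and empty the window again. Such a transition exists because $\omega$ is not the vacuum.
- For a defect, move the nearest particle on the left of the window into it by forward jumps, and empty the window again. This fills the first hole of each arm.

Let $M$ be the total number of holes filled.

Now take $R$ so large that the arms of $\omega$ are empty beyond $R$. By finitely many right jumps inside each arm, put the first particles at the positions prescribed by $\omega$ and push all the others beyond $R$. This is possible because the $k$-th particle starts at site $k$ for $k\le n$, and there are infinitely many holes. Call the result $\eta^R$.

The truncation of $\eta^R$ at $R$ is $\omega$, and $\eta^R\in\mathcal T_{j'}$ by Lemma A.3. Right jumps inside an arm do not increase its partial sums. So the arms $\sigma^R$ of $\eta^R$ and $\sigma^*$ of $\eta^*$ satisfy
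$$
\sum_{z=1}^y\sigma^R(z)\le\sum_{z=1}^y\sigma^*(z)+M\qquad(y\ge0),
$$
with $M$ independent of $R$.

*Step 3: contradiction.* By (A.1), the saturated arms started from $\eta^R$ have currents at least $J_t^{*,\pm}-M$, where $J^{*,\pm}$ are the currents of the process started from $\eta^*$. Since $J_t^{*,\pm}/t\to j+3\varepsilon$, the probability of $E_T$ for $\eta^R$ tends to one as $T\to\infty$, uniformly in $R$.

Apply Lemma A.2 to $\eta^R$, choosing first $T$ and then $R$ large. Together with (A.4), it gives $\mathbb P_{\eta^R}(B_T)\ge\frac14$. But on $B_T$ we have $\limsup_t J_t/t\le j+\varepsilon<j'$. This contradicts $\eta^R\in\mathcal T_{j'}$. ∎

### A.4. Proof of Lemma A.1

Consider the Feller process $X=(\eta,\hat\sigma^\pm)$ on the compact set $\{\sigma^\pm\le\hat\sigma^\pm\}$, and call its generator $\mathcal L$. The rate of $\hat J^\pm$ is $\hat w^\pm=1-\hat\sigma^\pm(1)$. Start $X^n$ from $\eta^n$ with $\hat\sigma^\pm=\sigma^\pm$, and let
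$$
\Pi_n=\frac1{tn}\int_0^{tn}\delta_{X^n_s}\,ds .
$$

The martingales associated with a local function $F$, with $J$ and with $\hat J^\pm$ have bounded jumps and bounded jump rates. Their fourth moments at time $tn$ are therefore $O(n^2)$, uniformly in the initial state. By Borel–Cantelli, almost surely,
$$
\Pi_n(\mathcal LF)\to0\ \text{ for all local }F,\qquad
\frac{J^n_{tn}}{tn}-\Pi_n(w)\to0,\qquad
\frac{\hat J^{n,\pm}_{tn}}{tn}-\Pi_n(\hat w^\pm)\to0 .
$$
Local functions form a core, so every limit point $\Pi$ of $\Pi_n$ is stationary. Hence $\Pi(w)\le\mathsf J$, which proves (i).

For (ii), let $\xi$ be a stationary ASEP on $\mathbb Z$ of density $\frac12$ that uses the clocks of a given arm on the bonds $(y,y+1)$, $y\ge0$. Its restriction to $y\ge1$ is a driven arm. By extremality of the Bernoulli measure, its current up to time $s$ is $\bar Js+o(s)$ almost surely. The hypothesis and the law of large numbers for $\xi_0$ give
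$$
\sup_{y\ge0}\sum_{z=1}^y\big(\sigma^n(z)-\xi_0(z)\big)=o(n)\quad\text{almost surely}.
$$
By (A.1) and (A.2), every limit point $\Pi$ satisfies $\Pi(\hat w^\pm)=\bar J$.

Decompose $\Pi$ into extremal stationary measures. By (A.2), almost every component $\Pi'$ also satisfies $\Pi'(\hat w^\pm)=\bar J$. Put $j=\Pi'(w)\in[0,\mathsf J]$.

By the ergodic theorem, a $\Pi'$-typical state $(\eta,\hat\sigma^\pm)$ has $\eta\in\mathcal T_j$ and saturated currents with asymptotic rate $\bar J$. Since $\sigma^\pm\le\hat\sigma^\pm$, inequality (A.1) shows that the saturated arms started from $\sigma^\pm$ have currents at least as large. Their lower asymptotic rate is thus at least $\bar J\ge\mathsf J$.

The maximum defining $\mathsf J$ is attained at an extremal stationary measure, so $\mathcal T_{\mathsf J}$ is not empty. Proposition A.4 with $j'=\mathsf J$ therefore excludes $j<\mathsf J$. Hence $\Pi(w)=\mathsf J$ for every limit point, which proves (ii). ∎

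## Appendix B. Uniqueness of solutions

We prove Lemma 2.2. Let $u$ be a solution.

*Upper bound.* For every absolutely continuous path $\gamma$,
$$
u(t,\gamma(t))-u(s,\gamma(s))\le\mathcal I_{s,t}(\gamma).
\tag{B.1}
$$
Indeed, $r\mapsto u(r,\gamma(r))$ is absolutely continuous. At almost every $r$ with $\gamma(r)\notin\mathcal A$, (S1) bounds its derivative by $\bar J+\dot\gamma(r)^2/(4v)$. At almost every $r$ with $\gamma(r)=a_i$, we have $\dot\gamma(r)=0$. Then (S2) and the Lipschitz property bound the derivative by $\mathsf J_i$. This proves (B.1), and so $u\le U[u_0]$.

*Lower bound.* Call a path on $[s,t]$ *calibrated* if it is $v$-Lipschitz and gives equality in (B.1). Restrictions and concatenations of calibrated paths are calibrated. So are their uniform limits: $A$ is lower semicontinuous because $\mathsf J_i\le\bar J$, and hence so is $\mathcal I$.

Among the calibrated paths ending at a given space-time point, there is therefore one with the earliest starting time. We call it *maximal*. By (S1), every point $(t,x)$ with $t>0$ and $x\notin\mathcal A$ is the end of a calibrated segment of positive duration. A maximal path thus starts at time $0$ or in $\mathcal A$.

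It remains to show that every point $(t,a_i)$ with $t>0$ is also the end of a calibrated path of positive duration. Maximal paths then start at time $0$, which gives $u\ge U[u_0]$.

Fix $0<\delta_0<\min\{t,d/2\}$. If some calibrated path on $[t-\delta_0,t]$ ends at $a_i$, we are done. Otherwise, by compactness, there are $0<\delta_1<\delta_0$ and a rational $0<r<d/2$ such that no calibrated path starting at time $t-\delta_0$ ends in
$$
\mathcal U=\{(s,x):\ t-\delta_1\le s\le t,\ x\in[0,1],\ |x-a_i|\le r\}.
$$

Let $(s,x)\in\mathcal U$. A maximal path ending there starts after time $t-\delta_0$, and hence starts in $\mathcal A$. It stays within distance $r+v\delta_0<d$ of $a_i$, so it meets $\mathcal A$ only at $a_i$. Let $s'$ be its last time at $a_i$. By calibration and (S2),
$$
u(s,x)\ \ge\ u(s',a_i)+\bar J(s-s')\ \ge\ u(s,a_i).
$$

The hypothesis of (S3) therefore holds at every time $s\in[t-\delta_1,t]$. Using rational parameters and then continuity, we obtain
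$$
u(t,a_i)=u(t-\delta,a_i)+\mathsf J_i\delta
$$
for all small $\delta>0$. The constant path at $a_i$ is calibrated on $[t-\delta,t]$, as required. ∎
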